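\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbf A}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\eb}{\textup{\'et},\Br}
\newcommand{\ov}{\overline}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\La}{\Lambda}
\newcommand{\adj}[1]{\langle #1\rangle}

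\title{Ramified open descent and strong approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend open descent from torsors to quotients by generically free actions of linear groups, when the ramification is nilpotent. We deduce strong approximation with \'etale Brauer--Manin obstruction for smooth varieties with a dense orbit whose stabilizer has a nilpotent group of components. These include all smooth spherical varieties.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Descent, in the sense of Colliot-Th\'el\`ene and Sansuc \cite{CTS87}, compares the adelic points of a smooth variety $X$ over a number field $k$ with those of the twists $f_\sigma:Y_\sigma\to X$ of a torsor $f:Y\to X$. Harari and Skorobogatov \cite{HS13} extended it to varieties with non-constant units. For torsors under tori, Wei \cite[Theorem 0.1]{Wei16} showed that a point orthogonal to $\Br_1(X)$ has a lift orthogonal to $\Br_1(Y_\sigma)$, so that strong approximation descends. Cao \cite{Cao18} treated connected linear groups, and then proved
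\begin{equation}\label{eq:cao}
X(\A_k)^{\eb}=\bigcup_{\sigma\in H^1(k,G)}f_\sigma\bigl(Y_\sigma(\A_k)^{\eb}\bigr)
\end{equation}
for torsors under any linear group $G$ \cite[Th\'eor\`eme 1.1]{Cao20}. Here $X(\A_k)^{\eb}$ is the \'etale Brauer--Manin set. It equals $X(\A_k)^{\Br}$ when $\ov X=X\times_k\ov k$ is simply connected.

These results need a torsor over the whole of $X$, whereas a quotient map is usually a torsor only over an open subset. For proper $X$ and rationally connected $Y$, such maps were handled by Harpaz and Wittenberg for tori and finite supersolvable groups \cite{HW20,HW24}, by Linh for connected groups \cite{Linh}, and by Demeio for finite solvable groups \cite{De26}. Those theorems concern weak approximation. They do not keep the point integral at the places where $\sigma$ ramifies. We prove a descent formula for the adelic topology, which assumes neither properness nor rational connectedness.

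Let $U\subset X$ be a dense open subset. The \emph{ramification group} of a connected finite \'etale Galois cover of $\ov U$ is the subgroup of its Galois group generated by the inertia groups at the codimension one points of $\ov X$. The ramification group of a geometrically integral $G$-torsor $V\to U$ is that of $\ov V/\ov G^\circ\to\ov U$. It is a subgroup of $\pi_0(\ov G)$, and is trivial if the torsor extends to $X$. Section 1 is devoted to the following result.

\begin{theorem}\label{thm:A}
Let $X$ and $Y$ be smooth geometrically integral $k$-varieties, with $Y$ quasi-projective. Let a linear algebraic group $G$ act on $Y$. Let $f:Y\to X$ be a $G$-invariant morphism which is a $G$-torsor over a dense open subset of $X$. Assume that
\begin{itemize}
\item[(a)] the ramification group is nilpotent (for instance, $\pi_0(\ov G)$ is nilpotent);
\item[(b)] an orbit map $\ov G^\circ\to\ov Y$ is surjective on $\pi_1$ and has finite kernel on $\Br$ (for instance, $\ov Y$ is simply connected and $\Br(\ov Y)$ is finite).
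\end{itemize}
Then, the closure being taken in $X(\A_k)$,
\[
X(\A_k)^{\eb}=\ov{\bigcup_{\sigma\in H^1(k,G)}f_\sigma\bigl(Y_\sigma(\A_k)^{\eb}\bigr)}.
\]
Under \textup{(a)} alone, $X(\A_k)^{\eb}$ lies in the closure of $\bigcup_\sigma f_\sigma(Y_\sigma(\A_k))$.
\end{theorem}

The last assertion addresses the ramified descent problem of Harari and Demeio. For that problem the algebraic Brauer group is insufficient, even when $G$ is finite abelian \cite{De21}. The equality is false without (b), see Example \ref{ex:b}.

In Section 2 we apply the method to varieties with a dense orbit. We say that $X$ satisfies \emph{strong approximation with \'etale Brauer--Manin obstruction off $\Sigma$} if the image of $X(\A_k)^{\eb}$ in $X(\A_k^\Sigma)$ lies in the closure of $X(k)$.

\begin{theorem}\label{thm:B}
Let $G$ be a connected linear algebraic group over $k$. Let $X$ be a smooth geometrically integral $G$-variety with a $G$-stable dense open subset $U$ such that $\ov U\cong\ov G/H$. Assume that $\pi_0(H)$ is nilpotent, or only that the ramification group of $\ov G/H^\circ\to\ov U$ is nilpotent.

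Let $\Sigma$ be a non-empty finite set of places such that each $k$-simple factor of $G^{sc}$ has a non-compact group of points over $\prod_{v\in\Sigma}k_v$. Suppose that $\Sigma$ contains the archimedean places or that $\ov k[X]^\times=\ov k^\times$. Then $X$ satisfies strong approximation with \'etale Brauer--Manin obstruction off $\Sigma$.
\end{theorem}

The earlier cases are those where $H$ is connected (\cite[Theorem 0.2]{Wei16}, \cite[Th\'eor\`eme 1.4]{Cao18}), where $X=U$ (\cite{BD13,De20}), and where $X$ is proper (\cite{De26} with \cite{Linh}, for solvable $\pi_0(H)$). Theorem \ref{thm:B} covers every smooth spherical variety (Corollary \ref{cor:sph}).

We do not know how to remove the nilpotency hypothesis. Without it, Theorem \ref{thm:B} for compactifications of quotients of $\SL_n$ by finite groups would solve the inverse Galois problem. Our main tool, Proposition \ref{prop:emb}, extended to metabelian groups would give quadratic fields whose class groups have arbitrarily large $3$-rank.

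\section{The proof of Theorem \ref{thm:A}}

We first solve a nilpotent embedding problem with a condition at every place. Problems of this kind are considered by Loughran and Santens in \cite{LS}. Varieties return in Lemma \ref{lem:etale}.

Let $\Gamma_k$ be the absolute Galois group of $k$ and $\Gamma_{k,S}$ its maximal quotient unramified outside $S$. Fix decomposition groups $\Gamma_v\subset\Gamma_k$. Let $K/k$ be a finite Galois extension with group $\Delta$, and let
\[1\to\Pi\to E\to\Delta\to1\]
be an extension with $\Pi$ finite nilpotent and $\mu_{2|\Pi|}\subset K$. Let $S_0$ consist of the places that are archimedean, divide $|\Pi|$, or ramify in $K$. A global (resp.\ local) \emph{solution} is a lift to $E$ of $\Gamma_k\to\Delta$ (resp.\ $\Gamma_v\to\Delta$). We also view a local solution as a map $\Gamma_v\to E\times_\Delta\Gamma_{k,S_0}$.

\begin{proposition}\label{prop:emb}
Let $x_1,\dots,x_m$ generate $\Pi$ as a normal subgroup of $E$. There is a finite subgroup $B\subset H^2(E\times_\Delta\Gamma_{k,S_0},\mu_{|\Pi|^\infty})$ with the following property. Let $S\supset S_0$ be finite, and let $(s_v)_{v\in S}$ be local solutions with $\sum_{v\in S}\inv_v(s_v^*b)=0$ for all $b\in B$. Then there is a surjective global solution $\rho$ such that
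\begin{itemize}
\item[(i)] for $v\in S$, $\rho|_{\Gamma_v}$ is $\Pi$-conjugate to $s_v$;
\item[(ii)] for $v\notin S$, either $\rho$ is unramified at $v$, or $\rho(\Gamma_v)$ lies in an $E$-conjugate of some $\adj{x_i}$.
\end{itemize}
\end{proposition}

The proof is guided by the analogy between primes and knots \cite{Mo}. We present a Galois group by relators satisfying one identity, as in a Heegaard splitting. Chebotarev's theorem controls the effect of a new prime on the relators to first order. Errors of higher order are cancelled by using three sets of primes in place of one. In order two this is the classical pigeonhole device for Scholz conditions in Shafarevich's theorem \cite[Chapter IX]{NSW}. Demeio \cite{De26}, following Smith, controls a third order term by a different combinatorial argument.

Until the end of Lemma \ref{lem:real}, fix a prime $\ell$ dividing $|\Pi|$. Let $\mu=\mu_{\ell^\infty}$ and $\Delta_\infty=\Gal(K(\mu)/k)$, and let $\chi$ be the $\ell$-adic cyclotomic character. Subgroups and submodules are closed, and generation is topological. An \emph{admissible group} is a finitely generated profinite group $\Phi$ with a surjection to $\Delta_\infty$ whose kernel $\Phi^1$ is pro-$\ell$. Homomorphisms of admissible groups are over $\Delta_\infty$. Put
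\[\La_\Phi=\Z_\ell[[\Phi]],\qquad \fa_\Phi=\ker(\chi:\La_\Phi\to\Z_\ell),\qquad [a,b]_\chi=aba^{-1}b^{-\chi(a)}\quad(b\in\Phi^1).\]
We drop the subscript from $\fa_\Phi$ when the group is clear.

A \emph{tuple} in $\Phi$ is a family $z=((g_j,r_j)_{1\le j\le d},(\lambda_p,t_p)_{p\in P})$ of elements of $\Phi$, with $P$ a finite ordered set, subject to three conditions: $r_j,t_p\in\Phi^1$; the $\lambda_p$ are trivial in $\Delta$; and the $g_j$ generate $\Phi$ modulo the normal closure of the $r_j$ and $t_p$. The $e=2d+|P|$ elements $g_j,r_j,\lambda_p$ are its \emph{free entries}. Put
\[\Omega(z)=\prod_j[g_j,r_j]_\chi\prod_p[\lambda_p,t_p]_\chi .\]
We call $z$ a \emph{cycle} if $\Omega(z)=1$.

\begin{lemma}\label{lem:absorb}
Let $z$ be a tuple in $\Phi$.

\textup{(i)} Let $\partial_1,\dots,\partial_e\in\La_\Phi$ be the Fox derivatives of $\Omega$ with respect to the free entries, the exponents being held fixed. If $A\subset\Phi^1$ is abelian and normal in $\Phi$, then multiplying the free entries on the left by $\delta\in A^e$ multiplies $\Omega(z)$ on the left by $\partial\delta=\sum\partial_i\delta_i$. The $\partial_i$ generate $\fa_\Phi$ as a right ideal.

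\textup{(ii)} Select either some of the pairs $(\lambda_p,t_p)$, or all the pairs $(g_j,r_j)$. Let $N$ be the normal closure of their second members. Let $M\subset\Phi^1$ be normal in $\Phi$, with $M=N$ in the second case. Suppose $\Omega(z)\in[M,N]$. Then $z$ becomes a cycle after multiplying the first members of the selected pairs by elements of $M$, and the other free entries by elements of $[M,N]$.
\end{lemma}

\begin{proof}
(i) Only the last assertion needs proof. The derivatives of $[a,b]_\chi$ are $1-aba^{-1}$ and $a+aba^{-1}u$, where $u=(b^{-\chi(a)}-1)/(b-1)$ is a unit of $\Z_\ell[[\adj b]]$ with augmentation $-\chi(a)$. Thus $\partial_i\in\fa_\Phi$.

Let $\xi$ be the class of $1$ in $\La_\Phi/\sum\partial_i\La_\Phi$, and let $\Phi_0=\{h\in\Phi:\xi h=\chi(h)\xi\}$. Suppose that $\xi$ is killed by both derivatives of $[a,b]_\chi$. Then $\xi a$ is fixed by $b$, and $\xi a=-\xi u$. Hence $\xi b=\xi$ and $\xi a=\chi(a)\xi$. Proceeding along the word $\Omega$, we get $g_j,r_j\in\Phi_0$. The derivative with respect to $\lambda_p$ shows that $\Phi_0$ contains a conjugate of $t_p$. Let $N'$ be the normal closure of all $r_j$ and $t_p$. Then $\Phi_0$ surjects onto $\Phi/N'$, and so $\Phi_0\cap N'$ surjects onto $N'^{\,\ab}$. As $N'$ is pro-$\ell$, we get $\Phi_0=\Phi$.

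(ii) Put $M_0=M$ and $M_{i+1}=[M_i,N]$. Suppose $\Omega(z)\in M_{i+1}$, and let $A=M_{i+1}/M_{i+2}$. For a selected pair $(a,b)$ and $h\in M_i$, replacing $a$ by $ah$ changes the class of $\Omega(z)$ in $A/\fa A$ by $\chi(a)[h,b]$. The maps $h\mapsto[h,b]$ are homomorphisms $M_i\to A/\fa A$, and their images generate. So we can arrange that $\Omega(z)$ maps into $\fa A$. By (i), a further change by elements of $M_{i+1}$ gives $\Omega(z)\in M_{i+2}$. These changes preserve $N$ and the conditions on a tuple. They converge, since $\bigcap M_i=1$.
\end{proof}

Let $I$ be a finite ordered set of \emph{colours}. Put $\Phi\adj I=N\rtimes\Phi$, where $N$ is the free pro-$\ell$ group on the profinite space of symbols ${}^ht_i$ $(h\in\Phi,\ i\in I)$. A homomorphism $\Phi\adj I\to\Phi'$ amounts to a homomorphism $\Phi\to\Phi'$ and images in $\Phi'^1$ for the $t_i$. In particular $\Phi\adj I\adj J=\Phi\adj{I\sqcup J}$.

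Let $z$ be a cycle in $\Phi$. An \emph{extension} of $z$ by $I$ is a cycle in $\Phi\adj I$ obtained by multiplying the free entries of $z$ by elements of $N$, and appending, for each colour $i$ in turn, a non-empty list of pairs $(\lambda_p,t_i)$. Its \emph{restriction} to $J\subset I$ is obtained by killing the other $t_i$ and deleting their pairs.

Write $\gamma_wN$ for the lower central series. A \emph{$w$-jet} is a tuple of the same shape with $\Omega\in\gamma_{w+1}N$, where the old free entries are taken modulo $\gamma_{w+1}N$ and the new $\lambda_p$ modulo $\gamma_wN$. Thus a $1$-jet consists of elements $\lambda_p^0\in\Phi$ and, for each colour $i$, a vector $\delta\in\La_\Phi^e$ with
\begin{equation}\label{eq:one}
\partial\delta+\sum_{p\text{ of colour }i}(\lambda^0_p-\chi(\lambda_p^0))=0 .
\end{equation}

The group $L_w=\gamma_wN/\gamma_{w+1}N$ is the degree $w$ part of the completed free Lie algebra on $\bigoplus_i\La_\Phi t_i$. Given the $\lambda^0_p$, define for $w\ge2$
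\[
d_w:L_w^e\oplus\bigoplus_{p\text{ new}}L_{w-1}\to L_w,\qquad
(\delta,\epsilon)\mapsto\partial\delta+\sum_p\lambda_p^0\,[\epsilon_p,t_{i(p)}],
\]
where $i(p)$ is the colour of $p$. Put $\cS_w(I)=\ker d_w$. The map $d_w$ preserves the multidegree in the colours, if $\epsilon_p$ is given one extra degree in $i(p)$. Restriction to $J$ is the projection onto the components involving only colours in $J$. An element is \emph{mixed} if each of its components involves at least two colours.

\begin{lemma}\label{lem:jet}
\textup{(i)} For $w\ge2$, the $w$-jets lifting a given $(w-1)$-jet form a non-empty principal homogeneous space under $\cS_w(I)$.

\textup{(ii)} Let $y$ be an extension of $z$ by $I$, let $J_1,\dots,J_s\subset I$ be disjoint, and let $*$ be a further colour. Let $q_a$ be $w$-jets on $J_a\cup\{*\}$ which agree with $y$ on $J_a$ and with each other on $\{*\}$. Then some extension of $z$ by $I\cup\{*\}$ restricts to $y$ and induces all the $q_a$.
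\end{lemma}

\begin{proof}
(i) Multiply the old free entries on the left by $\delta$, and the new $\lambda_p$ on the right by $\epsilon_p$. This changes the class of $\Omega$ in $L_w$ by $d_w(\delta,\epsilon)$. The image of $d_w$ contains $\fa L_w$ by Lemma \ref{lem:absorb}(i), and $L_w/\fa L_w$ is spanned by the $[L_{w-1},t_i]$. So $d_w$ is surjective.

(ii) The $1$-jet is given colour by colour. In each higher order, choose any lift by (i). Its differences from the prescribed restrictions agree on overlaps. By the multigrading they come from one element of the kernel of $d$ in that order, which we subtract. Then pass to the limit.
\end{proof}

Sending $t_1,t_2,t_3$ to one generator $t$ turns jets with three colours into jets with one colour. We call this \emph{folding}. A \emph{framing} is an element of $\cS_2$ with $\delta=0$ and $\epsilon_p\in\Z_\ell t_{i(p)}$. For $w>2$, the only framing in $\cS_w$ is $0$ by convention.

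\begin{lemma}\label{lem:polar}
Divide the new pairs of a one-colour jet into three non-empty consecutive lists, coloured $1,2,3$. For $w\ge2$, each element of $\cS_w$ is, up to a framing, the fold of a mixed element of $\cS_w(\{1,2,3\})$. The given jet is the fold of a three-colour jet.
\end{lemma}

\begin{proof}
For the first assertion we may, by compactness, replace $\La_\Phi$ by a finite quotient $(\Z/\ell^n)[\ov\Phi]$ through which $\chi\bmod\ell^n$ factors. Every $(\delta,\epsilon)\in\cS_w$ is the fold of a mixed element $c$ of the source of $d_w$. Then $d_wc$ lies in the group $\mathfrak K$ of mixed elements of $L_w$ with fold zero. Let $\mathfrak K_0\subset\mathfrak K$ be the image under $d_w$ of the mixed elements with fold zero. It contains $\fa\mathfrak K$, so it is a submodule. We compute $\mathfrak K/\mathfrak K_0$.

Take a bracket monomial with $w$ leaves of the form $ht$, and colour its leaves non-constantly. We claim that modulo $\mathfrak K_0$ the result is independent of the colouring. With three colours, any two non-constant colourings are joined by changes of one leaf, through non-constant colourings. For one such change, the difference is a monomial with a leaf $ht_i-ht_j$. By the Jacobi identity it is a combination of left-normed brackets that start with this leaf. Each of these is a mixed element $[\epsilon',h't_{i'}]$ where $\epsilon'$ has fold zero, so it lies in $\mathfrak K_0$. This proves the claim.

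It follows that $\mathfrak K/\mathfrak K_0$ is spanned by colourings of the defining relations of the free Lie algebra in degree $w$. Antisymmetry and Jacobi relations are multilinear in the leaves, so they give $0$. A monomial containing some $[a,a]$ gives $0$ if a non-constant colouring treats the two copies of $a$ alike. Such a colouring exists unless $w=2$. Hence $\mathfrak K=\mathfrak K_0$ for $w>2$. For $w=2$, the quotient is spanned by $[t_2,t_1]$. It is reached by $\epsilon_p\in\Z_\ell t_2$ with $i(p)=1$, which is mixed and folds to a framing. In both cases we can correct $c$ as required.

Framings lift to framings, so folding is surjective on each $\cS_w$. It is surjective on $1$-jets, because \eqref{eq:one} can be solved for each colour by Lemma \ref{lem:absorb}(i), and the first solution can be adjusted to give the right sum. The second assertion now follows from Lemma \ref{lem:jet}(i).
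\end{proof}

We turn to arithmetic. Fix a finite set $S\supset S_0$, and a finite Galois extension $K'/k$ containing $K$ with $[K':K]$ prime to $\ell$. Let $\cP$ be the set of primes outside $S$ that split completely in $K'$. For finite $P\subset\cP$, let $\cG_P$ be the Galois group over $k$ of the maximal pro-$\ell$ extension of $K$ unramified outside $S\cup P$. It is admissible. Write $\La_P$ and $\fa_P$ for its algebra and ideal, and omit $P$ when it is empty. We use four known facts.

\begin{itemize}
\item[(F1)] The kernel of $\Gamma_{k,S}\to\cG$ has no cohomology with coefficients $\Z/\ell$ in positive degrees (Neumann; \cite[X, \S4]{NSW}).
\item[(F2)] For $P\subset P'$, the kernel of $\cG_{P'}\to\cG_P$ is the free pro-$\ell$ product of the inertia groups above $P'\setminus P$ (Neukirch; \cite[X, \S5]{NSW}). So it is free pro-$\ell$, with abelianization $\bigoplus_{p\in P'\setminus P}\La_P/\La_P(\varphi_p-\chi(\varphi_p))$. Here $\varphi_p$ is a Frobenius element, and $1$ corresponds to a generator of inertia.
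\item[(F3)] For a compact $\La$-module $A$, let $\Ext(A)$ classify the extensions of $\cG$ by $A$ together with lifts, up to $A$-conjugacy, of $\Gamma_v\to\cG$ for $v\in S$. There is a natural isomorphism $\Ext(A)\cong\mathrm{Tor}_1^\La(\La/\fa,A)$. Indeed, for finite $A$, (F1) identifies $\Ext(A)$ with $H^2_c(O_{k,S},A)$, which is dual to $H^1(\cG,\mathrm{Hom}(A,\mu))$ by Artin--Verdier duality \cite[II.2.9, II.3.3]{Mi}. One then passes to the limit.
\item[(F4)] $H^3(\Gamma_{k,S},\mu)=0$, and $H^2(\Gamma_{k,S},\mu)$ maps onto the families in $\bigoplus_{v\in S}H^2(k_v,\mu)$ whose invariants have sum zero \cite[II.2.1, II.2.9]{Mi}.
\end{itemize}

\begin{lemma}\label{lem:base}
There are an admissible group $F$, a surjection $F\to\cG$, lifts $j_v:\Gamma_v\to F$ for $v\in S$, and a cycle $z_F=(g_j,r_j)_j$ in $F$, with the following properties.

\textup{(i)} The $r_j$ normally generate the kernel of $F\to\cG$.

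\textup{(ii)} Let $\Phi'\to\Phi$ be a surjection of admissible groups and $F\to\Phi$ a homomorphism. Given lifts to $\Phi'$ of the composites $\Gamma_v\to\Phi$, some lift $F\to\Phi'$ induces them up to conjugation by $\ker(\Phi'\to\Phi)$.

\textup{(iii)} Suppose that $(n_j)\in\La^d$ satisfies $\sum(g_j-\chi(g_j))n_j=0$. Then $n_j=D(r_j)$ for a derivation $D:F\to\La$ such that each $D\circ j_v$ is inner.
\end{lemma}

\begin{proof}
Let $\sigma_1,\dots,\sigma_d$ generate $\cG$, and put $a_j=\sigma_j-\chi(\sigma_j)$. By (F3), the elements of $\Ext(A)$ are represented by the solutions $(n_j)\in A^d$ of $\sum a_jn_j=0$. A solution representing $0$ lifts, along any surjection of modules, to a solution representing $0$. Let $Q$ be the module with generators $e_j$ and the single relation $\sum a_je_j=0$. Let $\mathcal H$ be the extension of $\cG$ by $Q$, with local lifts, represented by $(e_j)$.

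Take a surjection onto $\mathcal H$ from the free product of the $\Gamma_v$ $(v\in S)$ and a free profinite group of finite rank, extending the local lifts. Let $F_1$ be the maximal admissible quotient of this product. By compactness, there is a minimal subgroup $F\subset F_1$ that surjects onto $\mathcal H$ and contains a conjugate of the image of each $\Gamma_v$. The conjugating elements can be taken trivial in $\mathcal H$, and they define the $j_v$. There is a map $F_1\to F$ over $\mathcal H$ which is $j_v$ on $\Gamma_v$. Its restriction to $F$ is surjective by minimality. Hence $F$ is finitely generated and this restriction is an automorphism. So $F$ is a retract of $F_1$, and it inherits (ii) from $F_1$.

Let $R=\ker(F\to\cG)$. The class of $F/[R,R]$ in $\Ext(R^{\ab})$ maps to that of $\mathcal H$, so it has a representative lifting $(e_j)$. This representative defines a section $Q\to R^{\ab}$ carrying the second class to the first. We get a map of extensions $\mathcal H\to F/[R,R]$ that respects the local lifts up to conjugacy. It is surjective by minimality of $F$, so $R^{\ab}=Q$.

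Lift $\sigma_j,e_j$ to $g_j,r_j\in F$. Then $\Omega\in[R,R]$, and Lemma \ref{lem:absorb}(ii) gives a cycle satisfying (i). For (iii), push $\mathcal H$ out along $Q\to\La$, $e_j\mapsto n_j$, and use $\Ext(\La)=0$.
\end{proof}

Let $P\subset\cP$ be finite and ordered, and put $\cN_P=\ker(\cG_P\to\cG)$. An \emph{arithmetic cycle} for $P$ is an extension of $z_F$ by the colour set $P$, with one pair $(\lambda_p,t_p)$ for each colour, together with a lift $\theta:F\adj P\to\cG_P$ of $F\adj P\to F\to\cG$ such that
\begin{itemize}
\item[(A1)] for $v\in S$, $\theta j_v$ is $\cN_P$-conjugate to the natural map $\Gamma_v\to\cG_P$;
\item[(A2)] $\theta(r_j)=1$ for all $j$;
\item[(A3)] $\tau_p=\theta(t_p)$ and $\varphi_p=\theta(\lambda_p)$ are a generator of inertia and a Frobenius element at one place above $p$.
\end{itemize}
Here $r_j$ denotes the entry of the extended cycle. Under $\theta$ the derivatives with respect to the $g_j$ vanish, and the others give the operator
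\[\ov\partial(n)=\sum_j(g_j-\chi(g_j))n_j+\sum_p(1-\tau_p^{\chi(\varphi_p)})n_p .\]
A \emph{variation} with values in a $\La_P$-module $A$ is a derivation $D:F\adj P\to A$ with all $D\circ j_v$ inner, together with $a_p\in A$ such that $D(t_p)=(1-\tau_p)a_p$. Its \emph{effect} is the vector
\[\bigl((D(r_j))_j,\ (D(\lambda_p)-(1-\varphi_p)a_p)_p\bigr).\]
Applying $D$ to $\Omega=1$ shows that $\ov\partial$ kills every effect.

\begin{lemma}\label{lem:arith}
\textup{(i)} The map $\theta$ is surjective, and its kernel is normally generated by the $r_j$ and the $[\lambda_p,t_p]_\chi$.

\textup{(ii)} Every element of $Z=\ker(\ov\partial:\La_P^{d+|P|}\to\fa_P)$ is an effect.
\end{lemma}

\begin{proof}
(i) The quotient of $F\adj P$ by these relators is an extension of $\cG$ by a pro-$\ell$ group $\cN$. The module $\cN^{\ab}$ is generated by the $t_p$, and $(\varphi_p-\chi(\varphi_p))t_p=0$. By (F2), the map $\cN\to\cN_P$ is bijective on abelianizations and has free target. So it is bijective.

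(ii) The effects form a closed right submodule of $Z$. Let $\mathcal I$ be the augmentation ideal of $\Z_\ell[[\cN_P]]$. The map $\ov\partial$ is onto $\fa_P$, and $H_1(\cN_P,\fa_P)=H_2(\cN_P,\Z_\ell)=0$. Hence $Z/Z\mathcal I$ injects into $\La^{d+|P|}$. By Nakayama's lemma, it suffices to match the image $\bar n\in\La^{d+|P|}$ of each $n\in Z$ by an effect.

Lemma \ref{lem:base}(iii) gives a derivation $F\to\La$ matching the $\bar n_j$. Lift it to $\La_P$ by Lemma \ref{lem:base}(ii), take $a_p=0$, and subtract the effect. Now $\bar n_j=0$, so
\[\sum_p(1-\tau_p^{\chi(\varphi_p)})n_p\in\fa_P\mathcal I.\]
The isomorphism $\La_P\mathcal I/\fa_P\mathcal I\cong\cN_P^{\ab}$ sends $(\nu-1)h$ to $\chi(h)h^{-1}\cdot\nu$. By (F2) we get $\bar n_p\in(\varphi_p-1)\La$. Such a vector is matched by a variation with $D|_F=0$.
\end{proof}

\begin{lemma}\label{lem:prime}
Let $z$ be an arithmetic cycle for $P$, and let $(\delta,\lambda)$ be a $1$-jet over $z$ with one colour and one new pair. Suppose that $\varphi=\theta(\lambda)$ is the Frobenius element at a place above $q\in\cP\setminus P$. Then some extension of $z$ with this $1$-jet is an arithmetic cycle for $P\cup\{q\}$.
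\end{lemma}

\begin{proof}
Put $\cG'=\cG_{P\cup\{q\}}$ and $\cN=\ker(\cG'\to\cG_P)$. Let $\tau\in\cN$ generate an inertia group above the given place. By (F2),
\[A=\cN^{\ab}=\La_P\tau\cong\La_P/\La_P\pi,\qquad\text{where }\pi=\varphi-\chi(\varphi).\]
Choose a tuple $z'$ with the given $1$-jet, and let $N$ be the normal closure of $t_q$.

By Lemma \ref{lem:base}(ii), we can lift $\theta$ to $\theta':F\adj P\to\cG'$ so that (A1) holds and each $\theta'(t_p)$ generates an inertia group above the place in (A3). Choose Frobenius elements $\varphi_p'$ there that lift the $\varphi_p$. For $u\in\Z_\ell$ put $\theta'(t_q)=\tau^u$, and let
\[n(u)=\bigl((\theta'(r_j'))_j,\ (\theta'(\lambda_p')\varphi_p'^{-1})_p\bigr)\in A^{d+|P|}.\]
Then $n(u)=n(0)+u\bar\delta\tau$, where $\bar\delta\in\La_P^{d+|P|}$ consists of the images of the components of $\delta$ at the $r_j$ and $\lambda_p$. We have $\ov\partial n(0)=0$ since $\Omega(z)=1$, and $\ov\partial\bar\delta=-\pi$ by \eqref{eq:one}.

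Lift $n(0)$ to a vector $\tilde n$ over $\La_P$. Then $\ov\partial\tilde n\in\La_P\pi$, so $\ov\partial\tilde n=(u+\ov\partial y)\pi$ for some $u\in\Z_\ell$ and some vector $y$. The vector $\tilde n+u\bar\delta-y\pi$ lies in $Z$ and maps to $n(u)$. By Lemma \ref{lem:arith}(ii), $-n(u)$ is the effect of an $A$-valued variation $(D,a_p)$. Modulo $[\cN,\cN]$, multiply $\theta'$ by $D$ and conjugate the places above $p$ by $a_p$. Then lift back to $\cG'$ by Lemma \ref{lem:base}(ii). We now have $n(u)=0$.

We claim that $u$ is a unit. Otherwise, by Lemma \ref{lem:arith}(i), $\theta'$ induces a section of $\cG'/\cN^\ell[\cN,\cN]\to\cG_P$ whose image contains a decomposition group at each place of $S\cup P$. It yields a cocycle $c:\cG'\to A/\ell$ that is locally trivial at $S\cup P$, with $c(\tau)=\tau$. The group $\adj\varphi$ is isomorphic to $\Z_\ell$. So there are an open subgroup $\cG^*\ni\varphi$ of $\ker(\cG_P\to\Delta)$ and a character $\alpha:\cG^*\to\mu_\ell$ with $\alpha(\varphi)\ne1$. View $A/\ell$ as the space of $\Z/\ell$-valued measures on $\cG_P/\adj\varphi$. Composing $c$ with the mass of $\cG^*/\adj\varphi$ gives a character $\psi$ over the fixed field of $\cG^*$. It is locally trivial above $S\cup P$, and is ramified exactly at the given place above $q$. Thus $\alpha\cup\psi$ has exactly one non-zero local invariant. This contradicts the reciprocity law.

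Hence $\theta'(N)=\cN$. Modify $r'_j$ and $\lambda'_p$ by elements of $[N,N]$, and $\lambda'_q$ by an element of $N$, so that (A2) and (A3) hold exactly. Put $M=N\cap\ker\theta'$. Since $\cN$ is free, $\Omega(z')\in M\cap[N,N]=[M,N]$. Lemma \ref{lem:absorb}(ii) turns $z'$ into a cycle without changing its $1$-jet or its image under $\theta'$.
\end{proof}

Let $\iota:F\to\Phi$ be a homomorphism, and let $z$ be a cycle in $\Phi$ whose $t_p$ generate $\Phi$ together with $\iota(F)$. For an arithmetic cycle with as many pairs as $z$, the map $\iota$ and the $t_p$ of $z$ define a surjection $F\adj P\to\Phi$. We call $z$ \emph{realizable} if it is a limit of images of arithmetic cycles under these surjections. Realizability is preserved by
\begin{itemize}
\item limits (with $\iota$ and the $t_p$ fixed), and images under surjections $\Phi\to\Phi'$;
\item deleting a pair with $t_p=1$, which corresponds to deleting a prime from $P$;
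\item replacing $\lambda_p$ by $\lambda_pt_p^a$ with $a\in\Z_\ell$.
\end{itemize}
So realizable extensions are stable under restriction, folding and framing.

\begin{lemma}\label{lem:real}
Let $z$ be a realizable cycle in $\Phi$ and let $w\ge1$. Every $w$-jet over $z$ with one colour and $3^{w-1}$ new pairs is the jet of a realizable extension of $z$.
\end{lemma}

\begin{proof}
We use induction on $w$, for all $(\Phi,z)$ at once. By compactness it is enough to approximate the jet.

Let $w=1$, and let the jet be $(\delta,\lambda)$. Fix a finite quotient $(\Z/\ell^n)[\ov\Phi]$ of $\La_\Phi$ through which $\chi\bmod\ell^n$ factors, with $\ov\Phi$ dominating $\Delta$. Take an arithmetic cycle whose image has the same entries in $\ov\Phi$ as $z$, and the same derivatives in this quotient. Let $O$ and $\fb$ be the kernels of $F\adj P\to\ov\Phi$ and $\La_{F\adj P}\to(\Z/\ell^n)[\ov\Phi]$. Lift $\delta$ and $\lambda$ arbitrarily. The left side of \eqref{eq:one} then lies in $\fa\cap\fb$.

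Replacing $\lambda$ by $\lambda o$, with $o\in O$, changes its class modulo $\fa\fb$ by $\chi(\lambda)(o-\chi(o))$. The map $o\mapsto o-\chi(o)$ is a surjective homomorphism $O^{\ab}/\ell^n\to(\fa\cap\fb)/\fa\fb$. Also $\fa\fb=\partial(\fb^e)$. So for $\lambda$ in a non-empty open set of lifts, some lift of $\delta$ satisfies \eqref{eq:one}. As $[K':K]$ is prime to $\ell$, Chebotarev's theorem gives such a $\lambda$ with $\theta(\lambda)$ a Frobenius element above a prime of $\cP\setminus P$. Now apply Lemma \ref{lem:prime}.

Let $w\ge2$. By Lemma \ref{lem:polar}, the given jet is the fold of a $w$-jet $\zeta$ with colours $1,2,3$, each having $3^{w-2}$ pairs. Fix an open subgroup $O$ of the one-colour group $\cS_w$, and let $O_i\subset\cS_w(\{i\})$ be its preimage under folding.

A \emph{configuration} is a realizable extension $y$ of $z$ by any colour set $I$. Write $y'\ge y$ if $y$ is the restriction of $y'$ to an initial segment of its colours. A \emph{request of type $i$} on $J\subset I$ is a $w$-jet $q$ on $J\cup\{*\}$ which agrees with $y$ on $J$, and equals $\zeta|_{\{i\}}$ on $\{*\}$. It is \emph{met with error} $\varepsilon\in\cS_w(\{i\})$ if some configuration $y'\ge y$, with a new last colour $*$, induces the jet $q+\varepsilon$ on $J\cup\{*\}$.

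Requests of type $i$ on disjoint sets can be met with one common error. Indeed, glue them by Lemma \ref{lem:jet}(ii) to an extension of $y$ by $\{*\}$, and apply the induction hypothesis to $(\Phi\adj I,y)$. Let $N_*$ be the normal closure of $t_*$. The discrepancy lies in $\gamma_{w-1}N_*$ for the $\lambda_p$ of colour $*$, and in $\gamma_wN_*$ for all other free entries. As a difference of $w$-jets over $z$, it therefore involves only the colour $*$.

Next we fix the error in advance, by the colour focusing argument of Ramsey theory. We claim that, given $i$, any configuration has an enlargement $y_0$ admitting a coset $c$ of $O_i$ with the following property:
\begin{quote}
for every $y\ge y_0$, every request of type $i$ that avoids the colours of $y_0$ is met with an error in $c$.
\end{quote}
Suppose not, and list the cosets as $c_1,\dots,c_s$. We obtain configurations $y_1\le\dots\le y_s$ and requests $q_a$ for $y_a$, on disjoint sets, such that $q_a$ is not met with an error in $c_a$. Viewed as requests for $y_s$, they are all met with one error. This is a contradiction.

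The property persists when $y_0$ is enlarged. So one $y_0$ serves for $i=1,2,3$, with cosets $\varepsilon_i^0+O_i$. By Lemma \ref{lem:polar}, there is a mixed $\eta\in\cS_w(\{1,2,3\})$ such that $\eta+\sum\varepsilon_i^0$ folds to a framing. Starting from $y_0$, meet in turn the requests
\[(\zeta+\eta)|_{\{1\}},\qquad(\zeta+\eta+\varepsilon_1)|_{\{1,2\}},\qquad\zeta+\eta+\varepsilon_1+\varepsilon_2,\]
where $\varepsilon_i\in\varepsilon_i^0+O_i$ is the error made at step $i$. Since $\eta$ is mixed, these have types $1,2,3$. Restrict to the three colours so obtained, fold, and remove the framing. The result is realizable, and its $w$-jet differs from the given one by an element of $O$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:emb}]
Suppose first that $\Pi$ is an $\ell$-group. We show moreover that the primes outside $S$ where $\rho$ ramifies can be taken to split in any given $K'$ as above, with $B$ independent of $K'$. Put $\Phi=E\times_\Delta\Delta_\infty$.

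Consider the central extensions $1\to\mu\to\tilde\Pi\to\Pi\to1$ with a continuous action of $\Phi$ that lifts the actions on $\mu$ and $\Pi$, and for which $\Pi$ acts by conjugation through its lifts. There are finitely many of them, because $H^2(\Pi,\mu)$ and $Z^1(\Phi,\mathrm{Hom}(\Pi,\mu))$ are finite. Each gives a crossed module $\tilde\Pi\to E\times_\Delta\Gamma_{k,S_0}$, whose class in $H^3(\Gamma_{k,S_0},\mu)$ is zero by (F4). So there is an extension of $E\times_\Delta\Gamma_{k,S_0}$ by $\mu$ in which the preimage of $\Pi$ is $\tilde\Pi$, with the given action. Choose one for each $\tilde\Pi$, and let $B$ be generated by their classes.

An unramified local solution at a place outside $S_0$ kills $B$. So for each element of $\Pi$, we may add to $S$ a prime that splits in the first layer of $K(\mu)/K$, with the unramified solution sending Frobenius to that element. By Lemma \ref{lem:base}(ii), there is a map $F\to E\times_\Delta\cG$ over $\cG$ inducing the $s_v$ up to $\Pi$-conjugacy. The resulting map $\iota:F\to\Phi$ is surjective, as one sees on the Frattini quotient of $\ker(\Phi\to\Delta)=\Pi\times\Z_\ell$. Thus $z_0=\iota(z_F)$ is a realizable cycle. Write $(g_j,r_j)$ for its pairs, so that $r_j\in\Pi$.

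Write $\Phi\adj{1,\dots,m}=N\rtimes\Phi$. Let $\phi$ be its retraction to $\Phi$ with $\phi(t_i)=x_i$, and let $M=\ker\phi$. We construct an extension $z'$ of $z_0$ with all $r_j'$ and $\lambda_i$ in $M$. Choose $n_j\in N$ with $\phi(n_j)=r_j$. Start from the tuple with pairs $(g_j,n_j^{-1}r_j)$ and $(1,t_i)$. Its product $\Omega$ lies in $M\cap N$. Put $A=(M\cap N)/[M,N]$.

Let $\psi:A\to\mu$ be a continuous equivariant character. Pushing $N/[M,N]$ out along $\psi$ gives one of the groups $\tilde\Pi$. Let $b\in B$ be its class. By the hypothesis and (F4), we can subtract from $b$ a class in $H^2(\Gamma_{k,S},\mu)$ so that all $s_v^*b$ vanish. This does not change $\tilde\Pi$ or the action on it. By (F1), $b$ now comes from an extension $\tilde E$ of $E\times_\Delta\cG$, which is induced from an extension by a finite subgroup of $\mu$. By Lemma \ref{lem:base}(ii), our map lifts to $F\to\tilde E$. So $g_j,r_j$ have lifts $\tilde g_j,\tilde r_j\in\tilde E$ with $\prod[\tilde g_j,\tilde r_j]_\chi=1$. In $\tilde\Pi\rtimes\tilde E$ we then have
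\[\prod_j[\tilde g_j,n_j^{-1}\tilde r_j]_\chi=(\psi(\Omega),1).\]
The multiplication homomorphism $\tilde\Pi\rtimes\tilde E\to\tilde E$ sends $n_j^{-1}\tilde r_j$ into $\mu$, so it kills each factor. Hence $\psi(\Omega)=1$.

As $\psi$ was arbitrary, $\Omega$ maps into $\fa A$. By Lemma \ref{lem:absorb}(i), a change by elements of $M\cap N$ gives $\Omega\in[M,N]$. Lemma \ref{lem:absorb}(ii) then gives $z'$.

Choose $w$ with $\gamma_w\Pi=1$. Add pairs $(1,t_i)$ to $z'$ until each colour has $3^{w-1}$ pairs. Let $z_i$ be the image under $\phi$ of the restriction of $z'$ to $\{1,\dots,i\}$. It is the image, under $t_i\mapsto x_i$, of a one-colour extension of $z_{i-1}$. This image depends only on the $w$-jet of the extension. By Lemma \ref{lem:real} and induction on $i$, the cycle $z_m$ is realizable.

Hence there is an arithmetic cycle, and a surjection $F\adj P\to E$ induced by $\iota$, which kills all $r_j$ and $\lambda_p$ and sends each $t_p$ to some $x_i$. It kills $[\lambda_p,t_p]_\chi$, because $\chi(\lambda_p)\equiv1\bmod|\Pi|$. By Lemma \ref{lem:arith}(i) it factors through $\cG_P$. By (A1) and (A3), this is the required solution.

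For general $\Pi$, let $\Pi_{\ell'}$ be its prime-to-$\ell$ part. The group $E$ is the fibre product over $\Delta$ of the $E/\Pi_{\ell'}$. Let $B$ be the sum of the corresponding groups, and treat the primes $\ell$ in turn. At each step, take for $K'$ the field cut out by the solutions already found. Add to $S$ the new primes where they ramify, with trivial local solutions.
\end{proof}

Now let $X$ be smooth and geometrically integral, and let $U\subset X$ be dense and open. A \emph{Galois cover} of $U$ is a connected finite \'etale cover $\ov V\to\ov U$ that is Galois over $U$. Its group is an extension $1\to\Pi\to\cE\to\Gamma_k\to1$, of the form $E\times_\Delta\Gamma_k$ for all large $K$. A section $s$ of $\cE$ defines a $k$-form $V_s\to U$ of $\ov V$. A point of $U(k_v)$ defines a $\Pi$-conjugacy class of lifts $\Gamma_v\to\cE$. It lifts to $V_s(k_v)$ exactly when this class contains $s|_{\Gamma_v}$.

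\begin{lemma}\label{lem:etale}
Let $\ov X{}'$ be a Galois cover of $X$. Every $x\in X(\A_k)^{\eb}$ lifts to $X'_s(\A_k)^{\eb}$ for some section $s$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:cao} to the $E$-torsor $\ov X{}'/\Gamma_K\to X$. We get a twist $Z$ and a lift $(z_v)\in Z(\A_k)^{\eb}$. Let $Z_1$ be the component containing $z_{v_0}$ for some finite place $v_0$, and let $k_1$ be its field of constants. Each $z_v$ lying on $Z_1$ selects one place of $k_1$ above $v$. Pair with the classes in $\Br(k_1)$ that have invariant $1/2$ at the place selected by $z_{v_0}$ and at one other place. This shows that all non-complex places of $k_1$ are selected. Thus $k_1=k$, and $z_v\in Z_1$ for all non-complex $v$. At complex places choose any lift to $Z_1$. Then $Z_1$ is the required form.
\end{proof}

\begin{proposition}\label{prop:cover}
Let $\ov V$ be a Galois cover of $U$ with nilpotent ramification group. Let $\ov W$ be a smooth simply connected $\ov k$-variety with finite Brauer group. Suppose that $\cE$ acts on $\ov W$ continuously and semilinearly, so that each section $s$ defines a $k$-form $W_s$. Let $h:\ov V\to\ov W$ be equivariant. Then every $x\in X(\A_k)^{\eb}$ lies in the closure of the union of the images of the sets $V_s(\A_k)^{h^*\Br(W_s)}$.
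\end{proposition}

\begin{proof}
By purity, the quotient of $\ov V$ by the ramification group extends to a Galois cover of $X$. Using Lemma \ref{lem:etale}, we replace $X$ by a form of this cover. So we may assume that $\Pi$ is the ramification group.

First we ignore $\ov W$, but ask that $s(\Gamma_k)$ surject onto a given finite quotient of $\cE$. Let $x_i$ generate the inertia groups of the ramification divisors in the normalization of $\ov X$ in $\ov V$. On each divisor choose a point $Q_i$ where the normalization is smooth. It is fixed by $x_i$. Take $K$ so large that Proposition \ref{prop:emb} applies, $E$ dominates the given quotient, and the $Q_i$ are defined over $K$.

Choose a model $\mathcal X$ and a neighbourhood $\prod_{v\in S_1}\mathcal B_v\times\prod_{v\notin S_1}\mathcal X(O_v)$ of $x$, with $S_1\supset S_0$. Enlarge $S_1$ so that, outside $S_1$, the cover has good reduction and the images of the $Q_i$ are integral on $\mathcal X$. By the Lang--Weil estimates and Hensel's lemma, we may also assume that for $v\notin S_1$ every unramified $k_v$-form of $\ov V$ has an integral point.

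The group $B$ maps to a finite subgroup of $\Br(U)$. Apply Harari's formal lemma \cite[\S2]{Ha94}, in the integral form used in \cite[proof of Proposition 2.6]{CTX13}. It gives a finite set $S\supset S_1$ and points $u_v\in U(k_v)$, $v\in S$, lying in the factors of our neighbourhood, such that $\sum_{v\in S}\inv_vb(u_v)=0$ for all $b\in B$.

Let $\rho$ be given by Proposition \ref{prop:emb} for the local solutions defined by the $u_v$, and let $s$ be the corresponding section. The $u_v$ lift to $V_s$. At unramified places outside $S$, the form $V_s$ has integral points. Each remaining place $v$ splits in $K$, and $\rho(\Gamma_v)$ fixes an $E$-translate of some $Q_i$. This translate is therefore a smooth $k_v$-point of the twisted normalization, lying above $\mathcal X(O_v)$. By the implicit function theorem, $V_s$ has a $k_v$-point above $\mathcal X(O_v)$. So some point of $V_s(\A_k)$ maps into the neighbourhood.

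Now we treat the Brauer classes. The variety $\ov W$ has only constant units, and $\Pic(\ov W)$ is a lattice on which $\cE$ acts through a finite group. So $\Br(W_s)/\Br(k)$ is killed by an integer $n_0$ independent of $s$. Put $n=2n_0$. As $2\Br(k)$ is divisible, $\Br(W_s)$ is generated by $\Br(k)$ and the image of $H^2(W_s,\mu_n)$.

For $\ell\mid n$, let $n_\ell$ be the $\ell$-part of $n$. By the Merkurjev--Suslin theorem, the finite group $H^2(\ov V/\Pi_{\ell'},\mu_{n_\ell})$ dies in a finite Kummer $\ell$-extension of the function field. After shrinking $U$, it therefore dies on a Galois cover $\ov V_{\ell,1}$ of $U$, of $\ell$-power degree, dominating $\ov V/\Pi_{\ell'}$. Let $\ov V_{\ell,2}$ be the maximal abelian \'etale cover of $\ov V_{\ell,1}$ of exponent $n_\ell$. The compositum $\ov V{}'$ of $\ov V$ and all the $\ov V_{\ell,2}$ is a Galois cover of $U$, and is nilpotent over $\ov U$.

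Apply the reduction of the first paragraph, and then the argument above, to $\ov V{}'$. Its ramification group surjects onto $\Pi$, so the group left after the reduction still surjects onto $\cE$. We obtain a section $s'$, with image $s$ in $\cE$, and a point of $V'_{s'}(\A_k)$ above a point close to $x$. Moreover, $s(\Gamma_k)$ and $\cE$ have the same image in $\mathrm{Aut}\,H^2(\ov W,\mu_n)$. It remains to show that each $\beta\in H^2(W_s,\mu_{n_\ell})$ becomes constant on $V'_{s'}$.

The geometric class of $\beta$ is fixed by $s(\Gamma_k)$, hence by $\Pi$. Let $\Pi'$ be the $k$-form of $\Pi_{\ell'}$ defined by $s$. Pull $\beta$ back along the action $\Pi'\times W_s\to W_s$, and let $\beta'$ be its trace along the projection. Then $\beta'-|\Pi_{\ell'}|\beta$ is geometrically trivial. It is therefore constant, since $H^1(\ov W,\mu_{n_\ell})=0$. By base change $h^*\beta'=\varpi^*\varpi_*h^*\beta$, where $\varpi:V_s\to V_s/\Pi'$ is the quotient map. So $h^*\beta$ comes from $V_s/\Pi'$, up to a constant. On the form of $\ov V_{\ell,1}$, such a class is geometrically trivial. Its Hochschild--Serre component in $H^1(k,H^1(\ov V_{\ell,1},\mu_{n_\ell}))$ dies on the form of $\ov V_{\ell,2}$. There the class is constant.
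\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For a finite torsor over $X$, only finitely many twists have adelic points above a given compact set, and their maps on adelic points are proper. So $X(\A_k)^{\eb}$ is closed. The inclusion $\supset$ then follows from functoriality.

For the other inclusion we reduce to a finite cover, as in \cite{Linh}. Let $V\to U$ be the torsor given by $f$, and embed $G$ in $\SL_n$. After shrinking $U$, the induced $\SL_n$-torsor is trivial, so there is a $G$-morphism $V\to\SL_n$. Put $Y^+=Y\times\SL_n$ if (b) holds, and $Y^+=\SL_n$ otherwise. We have a $G$-morphism $V\to Y^+$. Let $W=Y^+/G^\circ$.

The sequences $\pi_1(\ov G^\circ)\to\pi_1(\ov Y{}^+)\to\pi_1(\ov W)\to1$ and
\[\Pic(\ov G^\circ)\to\Br(\ov W)\to\Br(\ov Y{}^+)\]
are exact, the second by \cite[Proposition 6.10]{Sa81}. The factor $\SL_n$ changes neither $\pi_1$ nor $\Br$. Classes from $\ov W$ vanish on orbits, and $\Pic(\ov G^\circ)$ is finite. Thus $\ov W$ is simply connected and $\Br(\ov W)$ is finite.

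Let $x\in X(\A_k)^{\eb}$. Apply Proposition \ref{prop:cover} to $V/G^\circ\to W$. It gives $s\in H^1(k,G/G^\circ)$ and an adelic point $y$ of $(V/G^\circ)_s$, above a point close to $x$, whose image lies in $W_s(\A_k)^{\Br}$.

The variety $W_s$ maps to $(\SL_n/G^\circ)_s$, a homogeneous space of $\SL_n$ with connected geometric stabilizers. For such spaces the Brauer--Manin obstruction to the Hasse principle is the only one \cite[Theorem 2.2]{Bo96}. So this space has a rational point. The fibre of $\SL_n\to\SL_n/G$ over its image defines a lift of $s$ to $H^1(k,G)$. After twisting by this lift, we may assume that $s$ is trivial.

Now $W(\A_k)^{\Br}=W(\A_k)^{\eb}$. By \eqref{eq:cao}, the image of $y$ lifts to $Y^+_\sigma(\A_k)^{\eb}$ for some $\sigma\in H^1(k,G^\circ)$. Since $V_\sigma=(V/G^\circ)\times_WY^+_\sigma$, we get a lift of $y$ to $V_\sigma(\A_k)\subset Y_\sigma(\A_k)$. If (b) holds, it lies in $Y_\sigma(\A_k)^{\eb}$.
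\end{proof}

\begin{corollary}\label{cor:desc}
Assume \textup{(a)} and \textup{(b)}. If all the $Y_\sigma$ satisfy strong approximation with \'etale Brauer--Manin obstruction off $\Sigma$, then so does $X$.
\end{corollary}

\begin{example}
Let a finite nilpotent $k$-group $G$ act linearly and faithfully on $\mathbb A^n$. Let $X$ be any smooth variety containing the smooth locus of $\mathbb A^n/G$ as a dense open subset. The preimage $Y\subset\mathbb A^n$ of that locus has complement of codimension at least two, so (b) holds. By Hilbert's Theorem 90 its twists have the same form. They satisfy strong approximation off any one place \cite[Lemma 1.1]{Wei14}. Hence $X$ satisfies strong approximation with \'etale Brauer--Manin obstruction off any one place.
\end{example}

\begin{example}\label{ex:b}
Take $k=\mathbb Q$, $G=1$, $X=\mathbb G_m$ and $Y=\mathbb G_m\setminus\{1\}$. By class field theory, $X(\A_k)^{\Br}=\mathbb Q^\times\mathbb R_{>0}$. Its points near $1$ have all finite components equal to $1$, so they do not come from $Y$. Thus (b) cannot be dropped from the equality in Theorem \ref{thm:A}.
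\end{example}

\section{Applications}

We now prove Theorem \ref{thm:B}. The next lemma collects standard facts.

\begin{lemma}\label{lem:geo}
Let a connected linear group $G$ act on a smooth geometrically integral variety $X$, with a dense orbit $U$ such that $\ov U\cong\ov G/H$.

\textup{(i)} The image of $\pi_1(\ov G)$ in $\pi_1(\ov U)$ is central. It corresponds to the cover $\ov G/H^\circ$, which is Galois over $U$.

\textup{(ii)} Let $X'\to X$ be finite \'etale, with $X'$ geometrically connected. Let $C\subset\pi_1(\ov G)$ be an open Galois-stable subgroup that maps into $\pi_1(\ov X{}')$. Then $C$ defines a $k$-isogeny $G'\to G$, and $G'$ acts on $X'$ with a dense orbit above $U$.

\textup{(iii)} Let $T$ be the torus dual to $\ov k[X]^\times/\ov k^\times$. The map $\pi_1(\ov X)^{\ab}\to\pi_1(\ov T)$ is surjective with finite kernel. If $T=1$, then any normal integral variety, finite and surjective over $\ov X$, on which a group isogenous to $\ov G$ acts compatibly, has only constant units.
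\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from the product formula for $\pi_1$, applied to the action map. The lifted action is unique, so it descends to $k$; see \cite[\S3]{Cao20}. The first assertion of (iii) follows from the Kummer sequence, since $\Pic(\ov X)$ is finitely generated. For the second, a unit is an eigenfunction of the group by Rosenlicht's lemma. Its norm is constant, so its character is torsion, hence trivial. As there is a dense orbit, the unit is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By purity, $N(X)=\ker(\pi_1(\ov U)\to\pi_1(\ov X))$ is generated by inertia groups. By Lemma \ref{lem:geo}(i), it is a central extension of the ramification group. So it is nilpotent.

Suppose first that $\ov X$ is simply connected, so that $\pi_1(\ov U)$ is nilpotent. Let $\ov Y$ be the smooth locus of the normalization of $\ov X$ in $\ov G/H^\circ$. The map $\pi_1(\ov G)\to\pi_1(\ov Y)$ is surjective, and $\pi_1(\ov Y)$ is finite by Lemma \ref{lem:geo}(iii). Let $G'\to G$ be the isogeny defined by the kernel of this map. Let $\ov W$ be the universal cover of $\ov Y$, and let $\ov V\subset\ov W$ be the preimage of $\ov U$. Then $\ov V$ is a Galois cover of $U$, nilpotent over $\ov U$. For each section $s$, the group $G'$ acts on $W_s$ with dense orbit $V_s$. The geometric stabilizers are connected, because $\pi_1(\ov G{}')\to\pi_1(\ov V)$ is surjective.

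The group $\Br(\ov W)$ is finite. Indeed, $\ov W$ is simply connected, so by the K\"unneth formula all its Brauer classes are $G'$-invariant in the sense of \cite[\S3]{Cao18}. They therefore lie in $\ker(\Br(\ov V)\to\Br(\ov G{}'))$, by loc.\ cit. This kernel is a quotient of the finite Picard group of the stabilizer \cite[Proposition 6.10]{Sa81}.

By Proposition \ref{prop:cover}, any $x\in X(\A_k)^{\eb}$ is close to the image of a point $y\in V_s(\A_k)$ orthogonal to $\Br(W_s)$, for some $s$. By \cite[Theorem 2.2]{Bo96}, $V_s(k)\neq\emptyset$. So $W_s$ has only constant units and contains a dense orbit $G'/G_0$ with $G_0$ connected. By \cite[Th\'eor\`eme 1.4(2)]{Cao18}, such a variety satisfies strong approximation with Brauer--Manin obstruction off any non-empty finite $\Sigma$ satisfying our non-compactness condition. Approximate $y$ by a point of $W_s(k)$ and map it to $X$. This settles the simply connected case.

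In general, let $x\in X(\A_k)^{\eb}$. Choose $n\ge1$ such that $n\pi_1(\ov G)$ has torsion-free image in $\pi_1(\ov X)$. This image defines a Galois cover of $X$. By Lemmas \ref{lem:etale} and \ref{lem:geo}(ii), we may replace $X$ by a form of this cover, $x$ by a lift, and $G$ by an isogenous group. This changes neither $N(X)$ nor $G^{sc}$. Now $\pi_1(\ov G)\to\pi_1(\ov X)$ is surjective, and $\pi_1(\ov X)\cong\pi_1(\ov T)$ by Lemma \ref{lem:geo}(iii). If the original variety had only constant units, then $T=1$ and we are done.

So assume that $\Sigma$ contains the archimedean places. The units define a $G$-morphism $\alpha$ from $X$ to a torsor under $T$, on which $G$ acts through a homomorphism $G\to T$. This homomorphism is surjective on $\pi_1$. Hence it is surjective with connected kernel $G_1$, and $G_1^{sc}=G^{sc}$. Over $\mathbb C$, the maps $\alpha$ and $\alpha|_U$ are fibre bundles with aspherical base. So each fibre $X_t$ is geometrically simply connected, and its dense $G_1$-orbit has geometric fundamental group $N(X)$. The first case thus applies to the fibres over rational points.

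The torsor under $T$ has a rational point $t$, by \cite[Theorem 2.2]{Bo96}. The action map $G\times X_t\to X$ is a $G_1$-torsor. By \eqref{eq:cao}, $x$ lifts to the \'etale Brauer--Manin set of a twist $G_\sigma\times(X_t)_\sigma$. Here $G_\sigma$ is a left $G$-torsor, and it has a rational point for the same reason. This point identifies the twist with the action map $G\times X_{t'}\to X$, for a rational point $t'$. Thus
\[x=g\cdot x',\qquad g\in G(\A_k)^{\Br},\quad x'\in X_{t'}(\A_k)^{\eb}.\]
Outside $\Sigma$, we can approximate $g$ by a point of $G(k)$, by \cite[Theorem 0.1]{BD13}. We can approximate $x'$ by a point of $X_{t'}(k)$, by the first case. The product of these points approximates $x$.
\end{proof}

\begin{corollary}\label{cor:sph}
Let $X$ be a smooth spherical variety under a connected reductive $k$-group $G$, and let $\Sigma$ be as in Theorem \ref{thm:B}. Then $X$ satisfies strong approximation with \'etale Brauer--Manin obstruction off $\Sigma$. If $\ov X$ is simply connected, the Brauer--Manin obstruction suffices.
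\end{corollary}

\begin{proof}
The subgroup $H^\circ$ is spherical, so $N_{\ov G}(H^\circ)/H^\circ$ is diagonalizable \cite[\S5.2]{BP87}. Hence $\pi_0(H)$ is abelian.
\end{proof}

\end{document}
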